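\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem*{definition1}{Definition}
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbf I}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}
\title{Regularity conditions on one vorticity component for the suitable weak solutions to the 3d Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a single component of the vorticity can decide the regularity of a solution to the 3d Navier-Stokes equations. We prove that a suitable weak solution with a Type I bound is regular at a point once the scaled $L^1$ norm of one vorticity component is small at one scale. Earlier criteria of this kind need two components. A blow-up argument reduces the matter to a Liouville theorem for ancient solutions with $\omega_3\equiv0$, which we obtain from a new scale-invariant monotone quantity. We also show, with no Type I bound and no symmetry assumption, that a solution with Schwartz data and $\omega_3\equiv0$ never blows up.
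\end{abstract}

\noindent{\bf MSC(2020):} 35Q30, 35B65, 35B53.\\
{\bf Keywords:} Navier-Stokes equations, suitable weak solutions, one vorticity component, Liouville theorem.

\section{Introduction}

We study the incompressible Navier-Stokes system in three dimensions,
\begin{equation}\label{NS}
u_t-\Delta u+u\cdot\nabla u+\nabla\Pi=0,\qquad \operatorname{div}u=0,
\end{equation}
with velocity $u$, pressure $\Pi$ and vorticity $\omega=\operatorname{curl}u$. Its local regularity theory is set in the following class, which goes back to Scheffer and to Caffarelli, Kohn and Nirenberg \cite{CKN}; see also Lin \cite{Lin}.

\begin{definition1}
A pair $(u,\Pi)$ is a suitable weak solution in a cylinder if
\begin{enumerate}[(i)]
\item $u\in L^\infty_tL^2_x\cap L^2_tW^{1,2}_x$ and $\Pi\in L^{3/2}$ there;
\item \eqref{NS} holds in the sense of distributions;
\item for almost every $t$ and all smooth $\phi\ge0$ vanishing near the parabolic boundary,
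$$\int|u|^2\phi\,dx\Big|_{t}+2\int^t\!\!\int|\nabla u|^2\phi\le\int^t\!\!\int|u|^2(\phi_t+\Delta\phi)+(|u|^2+2\Pi)u\cdot\nabla\phi .$$
\end{enumerate}
\end{definition1}

We write $x=(x_h,x_3)$, $u_h=(u_1,u_2)$, $\omega_h=(\omega_1,\omega_2)$, $\nabla_h=(\partial_1,\partial_2)$, and
$$Q(x,t,r)=B(x,r)\times(t-r^2,t),\qquad Q(r)=Q(0,0,r).$$
A point $(x,t)$ is regular if $u$ is bounded in some $Q(x,t,r)$, and singular otherwise. Following Albritton and Barker \cite{AB}, we say that $u$ obeys a \emph{Type I bound} in $\mathcal O$ if
$$\I(\mathcal O)=\sup\Big\{\operatorname*{ess\,sup}_{s}\frac1r\int_{B}|u(s)|^2+\frac1r\iint_{Q}|\nabla u|^2+\frac1{r^2}\iint_Q\big(|u|^3+|\Pi-\Pi_B|^{3/2}\big)\Big\}<\infty .$$
The supremum is over all $Q=Q(x,t,r)\subset\mathcal O$, with $B=B(x,r)$, $s\in(t-r^2,t)$, and $\Pi_B$ the spatial mean. For example, $\I(Q(1/2))$ is finite if $|u|\le C/\sqrt{-t}$ or $u\in L^\infty_tL^{3,\infty}_x$ in $Q(1)$; see \cite[Section 2]{AB}. Whether singularities can occur under a Type I bound is a well-known open question.

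By \cite{CKN}, the origin is regular if $r^{-1}\iint_{Q(r)}|\nabla u|^2$ is small for all small $r$. Tian and Xin \cite{TX} replaced $\nabla u$ by $\omega$, and Gustafson, Kang and Tsai \cite{GKT} allowed general mixed norms. Seregin \cite{Se} then asked how little needs to be small when a scaled norm of the whole solution is bounded. For the velocity, two components suffice by Wang and Zhang \cite{WZ}, and one by Wang and Wu \cite{WW} and Kukavica, Rusin and Ziane \cite{KRZ}; see also \cite{KN}. For criteria on one velocity component alone we refer to \cite{CW,WWZ,GXZ}.

For the vorticity, the theory has stopped at two components. Chae and Choe \cite{CC} proved regularity when
$$\omega_h\in L^q_tL^p_x,\qquad \frac3p+\frac2q\le2,\quad \frac32<p<\infty,$$
and Chae, Kang and Lee \cite{CKL} gave a local version. Wang and Wu \cite[Theorem 1.1]{WW} showed that the origin is regular if a scaled norm of $\omega$ is bounded and the same norm of $\omega_h$ is small. The geometric criteria have a similar character. Giga and Miura \cite{GM} exclude Type I blow-up when the vorticity is locally almost parallel to one line. Lei, Ren and Tian \cite{LRT} exclude any blow-up when $|\omega_h|\le C|\omega_3|+C$. We know of no criterion that restricts only one component of $\omega$, even under a Type I bound.

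The purpose of this paper is to give one.

\begin{theorem}\label{the1}
For every $M>0$ there is $\varepsilon(M)>0$ with the following property. Let $(u,\Pi)$ be a suitable weak solution in $Q(1)$ with $\I(Q(1))\le M$. If
\begin{equation}\label{small}
\frac1{r^3}\iint_{Q(r)}|\omega\cdot e|\,dxdt\le\varepsilon(M)
\end{equation}
for some $r\in(0,1]$ and some unit vector $e$, then $(0,0)$ is a regular point.
\end{theorem}

Thus, at a Type I singularity, every component of the vorticity has critical size at every scale. The proof follows the scheme of Wang and Wu \cite{WW}, which builds on \cite{Se,WZ}: pass to a limit in which the small components vanish, and use the structure of the limit system. Their limit systems have $\omega_h=0$ or $u_3=0$, and both were known to be regular. Ours is
\begin{equation}\label{lim}
u_t-\Delta u+u\cdot\nabla u+\nabla\Pi=0,\qquad\operatorname{div}u=0,\qquad\omega_3=0 .
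\end{equation}
It retains vortex stretching, and it contains the axisymmetric flows without swirl as a special case. We are not aware of a regularity theory for \eqref{lim} without symmetry. The main step is the following Liouville theorem.

\begin{theorem}\label{the2}
Let $u$ be a bounded mild solution of \eqref{NS} in $\R^3\times(-\infty,0)$ with $\I(\R^3\times(-\infty,0))<\infty$. If $\omega_3\equiv0$, then $u\equiv0$.
\end{theorem}

Here is the idea. If $\omega_3=0$, the vortex lines are the level curves of a function $f$ on each horizontal plane, and $u_3$ is constant along them. Analyticity allows us to arrange all vortex lines of a plane along one interval, however complicated the level sets are. The total variation $V(x_3,t)$ of $f$ along this interval is a subsolution of a one-dimensional conservation law. Hence the scale-invariant mass $\int V\,dx_3$ can only decrease, up to boundary terms. A nonzero ancient solution would lose a fixed amount of this mass infinitely often.

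The mass generalizes the norm $\iint|\omega_\theta|\,drdx_3$ of swirl-free axisymmetric flows; see \cite{GS}. Flipping the sign of the vorticity to obtain a critical flux bound, and localizing by regular shells, are ideas of Lei, Ren and Tian \cite{LRT}. They flip by the sign of $\omega_3$, which is not available here. Our factorization lemma is a version with parameters of a theorem of Mattei and Moussu \cite{MM}. Analyticity was used in a related way for steady planar Euler flows in \cite{EHSX}.

When $\omega_3$ vanishes exactly, the monotone quantity supplies the Type I bound by itself.

\begin{theorem}\label{the3}
Let $u$ be the maximal smooth finite-energy solution of \eqref{NS} in $\R^3\times[0,T)$ with divergence-free Schwartz data. If $\omega_3\equiv0$ in $\R^3\times(0,T)$, then $T=\infty$.
\end{theorem}

Theorem \ref{the1} also yields a one-component form of the Chae-Choe criterion, and a condition on the direction of the vorticity.

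\begin{coro}\label{cor}
Let $(u,\Pi)$ be a suitable weak solution in $Q(1)$ with $\I(Q(1))\le M$. Then $(0,0)$ is regular if either
\begin{enumerate}[(1)]
\item $\omega_3\in L^q_tL^p_x(Q(1))$ with $3/p+2/q\le2$ and $1\le q<\infty$; or
\item $|\omega_3|\le\delta|\omega|+C$ in $Q(1)$, where $\delta=\delta(M)>0$ is small and $C$ is arbitrary.
\end{enumerate}
\end{coro}

According to \cite{LRT}, the vorticity directions near a singularity cannot avoid any great circle. Part (2) says that near a Type I singularity they cannot concentrate along one either.

\begin{remark}
We do not remove the Type I bound from Theorem \ref{the1}. It is imposed at all centers, whereas the bound in \cite{WW} is imposed at one point. The constant $\varepsilon(M)$ is not explicit. In Theorem \ref{the3} the condition $\omega_3=0$ is assumed for all times, since the flow does not preserve it in general.
\end{remark}

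Section 2 recalls the known results we need and constructs the monotone quantity. Theorems \ref{the1} and \ref{the2} are proved in Section 3, and Theorem \ref{the3} in Section 4. The Appendix contains the argument on analytic functions.

\section{Notations and some auxiliary lemmas}

We denote by $D(y,\rho)$ an open disc in $\R^2$. The pair $\tau=(x_3,t)$ labels a horizontal plane at a given time, and we often write functions as $g(x_h,\tau)$. We begin with three known results.

\begin{lemma}\label{mild}
A bounded mild solution in $\R^3\times[t_1,t_2]$ is determined by its value at $t_1$. Each of its derivatives is bounded on $\R^3\times[t_1+s,t_2]$ in terms of $s>0$ and $\sup|u|$. It is real analytic in $(x,t)$ on $\R^3\times(t_1,t_2)$.
\end{lemma}

The first two statements are in \cite{KNSS}. Uniform analyticity estimates in $x$ and in $t$ are in \cite{Gu} and \cite{DZ}, and together they give joint analyticity \cite{Br}.

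The next lemma is due to Lei and Ren \cite{LR}. We use the version for cylinders stated in \cite[Section 2.2]{LRT}, after scaling.

\begin{lemma}\label{shell}
Given $M$, there are $\delta\in(0,1/10)$ and $C(M)$ such that the following holds. If $(u,\Pi)$ is suitable in $Q(y,s,2\rho)$ with $\I\le M$ there, then for some $a\in(2/3,3/4)$,
$$\rho|u|+\rho^2|\nabla u|+\rho^3|\nabla^2u|\le C(M)\quad\text{in }\ \mathcal Q((a+\delta)\rho)\setminus\mathcal Q((a-\delta)\rho).$$
Here $\mathcal Q(r)=\{|x_h-y_h|<r,\ |x_3-y_3|<r,\ s-r^2<t<s\}$.
\end{lemma}

\begin{lemma}[\cite{AB}, see also \cite{Lin,SS}]\label{blow}
\begin{enumerate}[(i)]
\item Let $(u^k,\Pi^k)$ be suitable in $Q(1)$ and bounded in $L^3\times L^{3/2}$. A subsequence converges in $Q(1/2)$ to a suitable weak solution, strongly in $L^3$ for the velocity and weakly in $L^{3/2}$ for the pressure. If every $u^k$ is singular at $(0,0)$, so is the limit.
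\item Let $u$ be suitable in $Q(r)$ and singular at $(0,0)$, with $\I(Q(r))<\infty$. Then some sequence of translated and rescaled copies of $u$ converges locally to a nonzero bounded mild solution in $\R^3\times(-\infty,0)$ with $\I<\infty$.
\end{enumerate}
\end{lemma}

Part (ii) is the construction in the proof of \cite[Theorem 1.1]{AB}.

In the next three lemmas, $u$ is a real analytic solution of \eqref{lim} in $\R^3\times J$, where $J$ is an open interval.

\begin{lemma}\label{pot}
There are analytic functions $f$ and $G$ with
$$\nabla_hf=(\omega_2,-\omega_1),\qquad\nabla_hG=u_3\nabla_hf .$$
The vectors $\nabla_hf$ and $\nabla_hu_3$ are everywhere linearly dependent. For some function $c(\tau)$,
\begin{equation}\label{feq}
\partial_tf+u_h\cdot\nabla_hf+\partial_3G-\Delta f=c(\tau).
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial_1\omega_1+\partial_2\omega_2=0$, the field $(\omega_2,-\omega_1)=\partial_3u_h-\nabla_hu_3$ has a potential $f$ on each plane. The third component of the vorticity equation reads $\omega\cdot\nabla u_3=0$, that is,
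$$\partial_1f\,\partial_2u_3-\partial_2f\,\partial_1u_3=0 .$$
So $u_3\nabla_hf$ has a potential $G$ as well. Both are analytic if we normalize them to vanish at $x_h=0$.

Now $\omega\times u=(\nabla_hG,-u_h\cdot\nabla_hf)$. Write \eqref{NS} as
$$u_t-\Delta u+\omega\times u+\nabla(\Pi+|u|^2/2)=0 .$$
Apply $\partial_3$ to the horizontal part and subtract $\nabla_h$ of the vertical part. This shows that the left side of \eqref{feq} has zero horizontal gradient.
\end{proof}

Let $\Omega$ be the open set of those $\tau\in\R\times J$ for which $\omega(\cdot,\tau)\not\equiv0$. The following lemma puts the vortex lines of each such plane in order. It is proved in the Appendix.

\begin{lemma}\label{unfold}
On $\R^2\times N$, for every open disc $N\subset\Omega$, there is a continuous function $\lambda$ with the following properties.
\begin{enumerate}[(i)]
\item $\nabla_h\lambda$ is continuous and equals $\pm\nabla_hf$. The sign is locally constant on $\{\omega\neq0\}$.
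\item For each $\tau\in N$ there are continuous functions $\Phi_\tau,\Upsilon_\tau$ on the interval $\lambda(\R^2,\tau)$ such that
$$f=\Phi_\tau(\lambda),\qquad u_3=\Upsilon_\tau(\lambda)\qquad\text{on the whole plane.}$$
The function $\Phi_\tau$ is piecewise linear with slopes $\pm1$. For compact $K\subset\R^2$, the number of its corners in $\lambda(K,\tau)$ is locally bounded in $\tau$.
\end{enumerate}
Up to a sign and an additive function of $\tau$, the construction is independent of $N$ and commutes with translations and scaling.
\end{lemma}

By (i), $|\nabla_h\lambda|=|\omega|$, and on convex sets $\nabla_h\lambda$ has the same Lipschitz bound in $(x_h,\tau)$ as $\nabla_hf$. By (ii) and the definition of $G$,
\begin{equation}\label{Gint}
G(x,\tau)-G(y,\tau)=\int_{\lambda(y,\tau)}^{\lambda(x,\tau)}\Upsilon_\tau\Phi_\tau'\,dl,\qquad x,y\in\R^2 .
\end{equation}

Fix a disc $D\subset\R^2$. Let $\lambda^+(\tau)$ and $\lambda^-(\tau)$ be the maximum and minimum of $\lambda(\cdot,\tau)$ on $\overline D$. On $D\times N$ we set
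\begin{align*}
w^+&=\lambda^+-\lambda,& w^-&=\lambda-\lambda^-,& V&=w^++w^-,\\
\Gamma^+&=\int_\lambda^{\lambda^+}\Upsilon_\tau\,dl,&\Gamma^-&=\int_{\lambda^-}^\lambda\Upsilon_\tau\,dl,&\Gamma&=\Gamma^++\Gamma^- .
\end{align*}
Changing the sign of $\lambda$ exchanges the labels $\pm$. Hence $V$ and $\Gamma$ are well-defined functions of $\tau\in\Omega$, and we extend them by zero. We have
\begin{equation}\label{Vb}
\operatorname*{osc}_{D}f\le V\le\operatorname{diam}D\,\sup_D|\omega|,\qquad|\Gamma^\pm|\le w^\pm\sup_D|u_3| .
\end{equation}
In particular $V$ is continuous on $\R\times J$. Finally, put
$$E(\tau)=\max_{\partial D}\big(|\Delta_hf|+|u_h||\nabla_hf|\big).$$
The next lemma is the key estimate of the paper.

\begin{lemma}\label{key}
The distribution $\nu=2E-(\partial_tV+\partial_3\Gamma-\partial_3^2V)$ is a non-negative measure on $\Omega$. On each $D\times N$,
\begin{equation}\label{weq}
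-dx_h\otimes\nu\ \le\ \partial_tw^\pm+u_h\cdot\nabla_hw^\pm+\partial_3\Gamma^\pm-\Delta w^\pm\ \le\ E .
\end{equation}
For $0\le\zeta\in C_0^\infty(\R)$ and $t_1<t_2$ in $J$,
\begin{equation}\label{mass}
\int V\zeta\,dx_3\Big|_{t_1}^{t_2}+\int_{\Omega\cap\{t_1<t<t_2\}}\zeta\,d\nu\le\int_{t_1}^{t_2}\!\!\int\big(V\zeta''+\Gamma\zeta'+2E\zeta\big)\,dx_3dt .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Smooth functions touching $w^+$.} Fix $(\bar x,\bar\tau)\in D\times N$. If $w^+(\bar x,\bar\tau)=0$, set $\underline w=\underline\Gamma=0$. Otherwise let
$$\lambda(\bar x,\bar\tau)=l_0<l_1<\dots<l_n=\lambda^+(\bar\tau),$$
where $l_1,\dots,l_{n-1}$ are the corners of $\Phi_{\bar\tau}$ between $l_0$ and $l_n$. Let $s_i$ be the slope on $(l_{i-1},l_i)$. For $1\le i\le n$ choose $y_i\in\overline D$ with $\lambda(y_i,\bar\tau)=l_i$. Since $D$ is connected, we can take $y_i\in D$ for $i<n$. With $y_0=x_h$ variable, define
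\begin{align*}
\underline w(x_h,\tau)&=\sum_{i=1}^ns_i\big(f(y_i,\tau)-f(y_{i-1},\tau)\big),\\
\underline\Gamma(x_h,\tau)&=\sum_{i=1}^ns_i\big(G(y_i,\tau)-G(y_{i-1},\tau)\big).
\end{align*}
Near $(\bar x,\bar\tau)$ the values $\lambda(y_i,\tau)$ are still increasing in $i$. Let $s(l)=s_i$ between the values with indices $i-1$ and $i$, and $s(l)=0$ above the last one. By \eqref{Gint},
$$w^+-\underline w=\int_\lambda^{\lambda^+}(1-s\Phi'_\tau)\,dl,\qquad\Gamma^+-\underline\Gamma=\int_\lambda^{\lambda^+}\Upsilon_\tau(1-s\Phi'_\tau)\,dl .$$
The factor $1-s\Phi_\tau'$ is non-negative. So in both cases, if $K>0$ bounds $|u_3|$ on $\overline D$ for $\tau$ near $\bar\tau$,
\begin{equation}\label{touch}
|\Gamma^+-\underline\Gamma|\le K(w^+-\underline w)\ \text{ near }(\bar x,\bar\tau),\qquad w^+=\underline w\ \text{ at }(\bar x,\bar\tau).
\end{equation}

In particular $\Gamma^+$ is continuous. At every point, $w^+$ and $Kw^+\pm\Gamma^+$ are touched from below by smooth functions. The Hessians of these functions are locally bounded, because $n$ is. Hence $w^+$ and $Kw^+\pm\Gamma^+$ are locally semiconvex. It follows that $w^+$ and $\Gamma^+$ are locally Lipschitz, and that $\Delta w^+$ is a measure with non-negative singular part.

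\emph{Step 2. Proof of \eqref{weq}.} By Step 1 and Alexandrov's theorem, it suffices to check the upper bound for $w^+$ at points $(\bar x,\bar\tau)$ where $w^+$ is twice differentiable. There \eqref{touch} shows that $w^+,\Gamma^+$ have the same first derivatives as $\underline w,\underline\Gamma$, and that $\Delta w^+\ge\Delta\underline w$. If $\underline w=\underline\Gamma=0$, we are done. Otherwise write
$$\underline w=-s_1f(x_h,\tau)+\sum_{i=1}^nc_if(y_i,\tau),\qquad c_i=s_i-s_{i+1},\quad s_{n+1}=0,$$
and likewise for $\underline\Gamma$. The coefficients add up to zero, so $c(\tau)$ cancels when we apply \eqref{feq}. We obtain
$$\partial_t\underline w+u_h\cdot\nabla_h\underline w+\partial_3\underline\Gamma-\Delta\underline w=\sum_{i=1}^nc_i\,(\Delta_hf-u_h\cdot\nabla_hf)(y_i,\tau).$$

Since $f=\Phi_{\bar\tau}(\lambda)$, the function $c_if(\cdot,\bar\tau)$ has a local maximum at $y_i$ relative to $\overline D$. Thus every term with $y_i\in D$ is non-positive. Only $y_n$ can lie on $\partial D$, and $|c_n|=1$. So the sum is at most $E$.

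The same argument applies to $w^-$. Adding the two upper bounds gives $\nu\ge0$. The lower bounds in \eqref{weq} follow from $w^\pm=V-w^\mp$ and $\Gamma^\pm=\Gamma-\Gamma^\mp$.

\emph{Step 3. Proof of \eqref{mass}.} Take a smooth convex $\beta$ with $\beta=0$ on $[0,\epsilon]$, $\beta'=1$ on $[2\epsilon,\infty)$ and $\beta''\le2/\epsilon$. For $0\le\varphi\in C_0^\infty(\R\times J)$, the function $\varphi\beta'(V)$ is Lipschitz with compact support in $\Omega$. Testing $\nu$ with it gives
$$\int\varphi\beta'(V)\,d\nu=\iint\beta(V)(\varphi_t+\partial_3^2\varphi)+\beta'(V)(\Gamma\partial_3\varphi+2E\varphi)+\varphi\beta''(V)\big(\Gamma\partial_3V-|\partial_3V|^2\big).$$
By \eqref{Vb}, the last integrand is at most $\varphi\beta''(V)\Gamma^2/4\le C\epsilon\varphi$. Let $\epsilon\to0$, and then let $\varphi$ tend to $\zeta(x_3)\mathbf 1_{(t_1,t_2)}(t)$.
\end{proof}

The last lemma shows that, under a Type I bound, distant parts of a plane contribute little to $\lambda$.

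\begin{lemma}\label{path}
Let $u$ be as in Theorem \ref{the2}, with $\omega_3\equiv0$ and $\I\le M$. Let $N\subset\Omega$ be a disc contained in $(z-1,z+1)\times(-1,0)$ for some $z$. For $x,y\in\R^2$ and $\rho\ge2$, there are $x'\in D(x,\rho)$ and $y'\in D(y,\rho)$ such that
$$|\lambda(x',\tau)-\lambda(y',\tau)|\le C(M)/\rho\qquad\text{for all }\tau\in N .$$
\end{lemma}

\begin{proof}
Let $\rho_j=2^j\rho$ for $j\ge0$. Lemma \ref{shell} provides a circle $C_j(x)$ with center $x+(-1)^j\rho_je_1/2$ and radius in $(\frac23\rho_j,\frac34\rho_j)$, on which $|\omega|\le C\rho_j^{-2}$ for all $\tau\in N$. The oscillation of $\lambda(\cdot,\tau)$ on this circle is at most $C/\rho_j$.

The circle meets the line $x+\R e_1$ at distance more than $\frac76\rho_j$ on one side of $x$. On the other side it meets the line at a distance between $\frac16\rho_j$ and $\frac14\rho_j$. The sides alternate with $j$. So the discs bounded by $C_j(x)$ and $C_{j+1}(x)$ overlap and neither contains the other, and the two circles intersect. For the same reason $C_j(x)$ meets $C_{j+1}(y)$ when $j$ is large.

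Take $x'\in C_0(x)\cap D(x,\rho)$ and $y'\in C_0(y)\cap D(y,\rho)$, and add the oscillations along this chain of circles.
\end{proof}

\section{Proofs of Theorems \ref{the1} and \ref{the2}}

We prove the Liouville theorem first.

\begin{proof}[Proof of Theorem \ref{the2}]
Let $\I\le M$ and suppose that $u\not\equiv0$. By Lemma \ref{mild}, $u$ is analytic, so the results of Section 2 apply.

\emph{Step 1. The measure $\nu$ has bounded mass.} For $L>0$, apply Lemma \ref{shell} at $(0,0)$ with $\rho=L$. Let $\nu_L$ be the measure of Lemma \ref{key} for the disc $D(0,aL)$. Choose a cut-off $\zeta$ supported in $|x_3|<aL$, equal to $1$ for $|x_3|\le(a-\delta)L$, with $L|\zeta'|+L^2|\zeta''|\le C(M)$.

Take $t_1=-a^2L^2$. By Lemma \ref{shell} and \eqref{Vb}, for $t_1\le t<0$ we have:
\begin{itemize}
\item $E\le CL^{-3}$ on the support of $\zeta$;
\item $V\le CL^{-1}$ and $|\Gamma|\le CL^{-2}$ on the support of $\zeta'$;
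\item $V\le CL^{-1}$ on the support of $\zeta$ at time $t_1$.
\end{itemize}
Letting $t_2\to0$ in \eqref{mass}, we get
\begin{equation}\label{total}
\nu_L\big(\Omega\cap\{|x_3|<L/2,\ -L^2/4<t<0\}\big)\le C(M).
\end{equation}
Both sides are invariant under the scaling of \eqref{NS}.

\emph{Step 2. Rescaling where $\nu$ is small.} Let $m(t)=\|u(t)\|_{L^\infty}$. By uniqueness, $m(t)>0$ for all sufficiently negative $t$. Start from such a time $t$. If $m(t')>2m(t)$ for some $t'\in[t-m(t)^{-2},t]$, replace $t$ by $t'$. This process stops because $u$ is bounded. Repeating it from earlier and earlier times, we find disjoint intervals
$$I_j=[t_j-m_j^{-2},t_j],\qquad m_j=m(t_j)>0,\qquad m\le2m_j\ \text{ on }I_j .$$
Choose $x_j\in\R^3$ with $|u(x_j,t_j)|\ge m_j/2$. For $k\ge4$ put
$$L_k=k\max_{j\le k}\big(|x_j|+|t_j|^{1/2}+m_j^{-1}\big).$$
By \eqref{total}, there is $j=j(k)\le k$ for which the part of $\Omega$ in $\{|x_3|<L_k/2\}\times I_j$ has $\nu_{L_k}$-measure at most $C/k$. Set
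$$u^k(x,t)=m_j^{-1}u\big(x_j+m_j^{-1}x,\ t_j+m_j^{-2}t\big).$$
Denote by $D^k$ the rescaled disc, and mark all other rescaled objects by $k$ as well. Since $m_jL_k\ge k$, we have the following.
\begin{enumerate}[(a)]
\item $u^k$ satisfies the hypotheses of the theorem with the same $M$. Also $|u^k|\le2$ for $-1\le t\le0$, and $|u^k(0,0)|\ge1/2$.
\item The discs $D^k$ exhaust $\R^2$.
\item On bounded subsets of $\R\times(-1,0)$, the mass of $\nu^k$ tends to zero and $E^k\to0$ uniformly.
\item For $\tau$ in such a set, $\omega^k\to0$ uniformly within any fixed distance of $\partial D^k$.
\end{enumerate}

By Lemma \ref{mild}, all derivatives of $u^k$ are uniformly bounded in $\R^3\times[-1/2,0]$. A subsequence converges there locally, with all derivatives, to a bounded divergence-free field $v$. It satisfies $v(0,0)\ne0$ and $\int_{B(0,r)}|v(x,0)|^2dx\le Mr$ for all $r$. If $v(\cdot,0)$ were curl-free, it would be constant and hence zero. So $\operatorname{curl}v\neq0$ at some point $(\bar x,\bar\tau)$ with time coordinate in $(-1/2,0)$.

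Take a small disc $N\subset\R\times(-1/2,0)$ centered at $\bar\tau$. For large $k$ we have $N\subset\Omega^k$, and Lemma \ref{unfold}(i), applied near $\bar x$, gives
\begin{equation}\label{Vlow}
V^k(\bar\tau)\ge c_0>0 .
\end{equation}

\emph{Step 3. Compactness of $w^{k,\pm}$.} Lemma \ref{path} gives, for $x,y\in\R^2$, $\tau\in N$ and $\rho\ge2$,
\begin{equation}\label{far}
|\lambda^k(x,\tau)-\lambda^k(y,\tau)|\le\rho\sup_{D(x,\rho)}|\omega^k(\cdot,\tau)|+\rho\sup_{D(y,\rho)}|\omega^k(\cdot,\tau)|+\frac C\rho .
\end{equation}
The fields $\nabla_h\lambda^k$ are uniformly bounded and uniformly Lipschitz. The points $x',y'$ in Lemma \ref{path} do not depend on $\tau$. Hence, between $\tau$ and $\tau'$, the difference $\lambda^k(x,\cdot)-\lambda^k(y,\cdot)$ changes by at most $C\rho|\tau-\tau'|+C/\rho$, uniformly in $x$, $y$ and $k$. It follows that the functions $w^{k,\pm}$ are uniformly bounded and equicontinuous on $D^k\times N$, and so are their horizontal gradients.

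Fix $\rho$ so large that $C/\rho\le c_0/2$ in \eqref{far}. Apply \eqref{far} to a maximum point and a minimum point of $\lambda^k(\cdot,\bar\tau)$ on $\overline{D^k}$. By \eqref{Vlow}, one of them, say $y_k$, satisfies
\begin{equation}\label{sig}
\sup_{D(y_k,\rho)}|\omega^k(\cdot,\bar\tau)|\ge\frac{c_0}{4\rho}.
\end{equation}
Changing the sign of $\lambda^k$ if necessary, we may assume that $y_k$ is the maximum point. By (d), $\operatorname{dist}(y_k,\partial D^k)\to\infty$.

\emph{Step 4. The contradiction.} Translate $y_k$ to the origin and pass to a subsequence. Locally in $\R^2\times N$, we have $u^k\to\tilde u$ smoothly, and $w^{k,+}\to w$ uniformly together with the horizontal gradients. By \eqref{Vb} and (a), $\Gamma^{k,+}$ converges weakly to $bw$ for some measurable $b$ with $|b|\le2$. By \eqref{weq} and (c),
$$\partial_tw+\tilde u_h\cdot\nabla_hw+\partial_3(bw)-\Delta w=0,\qquad w\ge0,\qquad w(0,\bar\tau)=0 .$$

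Both $\nabla_hw$ and $bw$ are bounded, so interior estimates for the heat equation give $\nabla w\in L^2_{loc}$. Thus $w$ is a continuous weak solution of a uniformly parabolic equation in divergence form with bounded coefficients. By the Harnack inequality \cite{AS}, it vanishes on $\R^2\times\{\tau\}$ for all $\tau$ close to $\bar\tau$ with an earlier time coordinate. By continuity, $w(\cdot,\bar\tau)\equiv0$.

On the other hand $|\nabla_hw|=\lim|\omega^k|$, which by \eqref{sig} is not identically zero at $\bar\tau$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the1}]
By scaling and rotation we may take $r=1$ and $e=e_3$. If the theorem fails, there are suitable weak solutions $(u^k,\Pi^k)$ in $Q(1)$, all singular at $(0,0)$, with
$$\I(Q(1))\le M,\qquad\iint_{Q(1)}|\omega_3^k|\,dxdt\to0 .$$
After subtracting from $\Pi^k$ its mean over $B(0,1)$, we can apply Lemma \ref{blow}(i). The limit is a suitable weak solution in $Q(1/2)$ which is singular at $(0,0)$ and has $\omega_3=0$. By lower semicontinuity it satisfies $\I(Q(1/2))\le M$.

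Lemma \ref{blow}(ii) now produces a nonzero bounded mild ancient solution with $\I<\infty$. The identity $\omega_3=0$ is preserved by translations, scaling and limits. This contradicts Theorem \ref{the2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $e=e_3$. In case (1), H\"older's inequality bounds the left side of \eqref{small} by $Cr^{2-3/p-2/q}\|\omega_3\|_{L^q_tL^p_x(Q(r))}$. This tends to zero with $r$, since $q<\infty$. In case (2), the left side is at most $C_1\delta M^{1/2}+C_2r^2$, where $C_1$ is absolute. In both cases Theorem \ref{the1} applies.
\end{proof}

\section{Proof of Theorem \ref{the3}}

We use the following result of Seregin and Zhou \cite{SZ}. If a suitable weak solution in $\R^3\times(t_1,T)$ satisfies
\begin{equation}\label{besov}
\sup_{t_1<t<T}\ \sup_{s>0}\ s^{1/2}\|e^{s\Delta}u(t)\|_{L^\infty}<\infty,
\end{equation}
that is, $u\in L^\infty_t\dot B^{-1}_{\infty,\infty}$, then its scaled energies are locally uniformly bounded up to time $T$. The scaled pressure is then bounded as well \cite[Section 2]{AB}. So $\I$ is finite in a small cylinder $Q(x_0,T,r)$ for every $x_0$.

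\begin{proof}[Proof of Theorem \ref{the3}]
Suppose that $T<\infty$, and fix $0<t_1<t_2<T$. On $[0,t_2]$ the velocity is mild and bounded with all its derivatives, and it is analytic for $t>0$. The vorticity solves a linear parabolic system with bounded smooth coefficients and Schwartz data. Hence $\omega$ and $\nabla\omega$ decay faster than any power of $|x|$, uniformly on $[0,t_2]$.

Let $V_R,\Gamma_R,E_R$ correspond to the disc $D(0,R)$. Integrating $|\nabla_h\lambda|=|\omega|$ along rays from $x_h=0$, we find on $[t_1,t_2]$ that
$$V_R+|\Gamma_R|\le C(1+|x_3|)^{-2},\qquad E_R\le CR^{-2},$$
with $C$ independent of $R$. Use \eqref{mass} with $\zeta=\chi(x_3/R)$, where $\chi$ is a standard cut-off. Its right side tends to zero as $R\to\infty$.

Subtract from $f$ a function of $\tau$ so that $f\to0$ as $|x_h|\to\infty$. Then \eqref{Vb} and Fatou's lemma give
\begin{equation}\label{crit}
\int_\R\sup_{x_h}|f(x_h,x_3,t_2)|\,dx_3\le\sup_R\int_\R V_R(x_3,t_1)\,dx_3=:C_1 .
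\end{equation}
The constant $C_1$ is finite and does not depend on $t_2$.

The function $f$ decays rapidly and $\operatorname{curl}(fe_3)=-\omega$. Therefore $u=-\mathbb P(fe_3)$, where $\mathbb P$ is the Leray projection. The kernel of $e^{s\Delta}\mathbb P$ is bounded by $C(\sqrt s+|x|)^{-3}$, whose integral over any horizontal plane is at most $Cs^{-1/2}$. By \eqref{crit},
$$\|e^{s\Delta}u(t_2)\|_{L^\infty}\le CC_1s^{-1/2}.$$
This is \eqref{besov}.

So a Type I bound holds near each point $(x_0,T)$, and Theorem \ref{the1} shows that each of these points is regular. For large $|x|$ the solution is bounded up to time $T$, by finiteness of the energy and the $\varepsilon$-regularity theorem of \cite{CKN}. Hence $u$ is bounded on $\R^3\times(t_1,T)$ and can be continued beyond $T$. This contradicts maximality.
\end{proof}

\appendix
\section{Appendix}

We prove Lemma \ref{unfold}. All germs are real analytic. We use the Weierstrass preparation and division theorems, and the fact that a ring $\R\{\cdots\}$ of convergent power series is integrally closed.

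A \emph{profile} at $(\eta_0,\tau_0)\in\R\times\R^2$ is a pair of germs $F(\eta,\tau)$, $U(\eta,\tau)$ such that $F(\cdot,\tau_0)$ is not constant and
\begin{equation}\label{rat}
S(F,\tau)\,\eta=P(F,U,\tau)
\end{equation}
for some germs $P$ and $S\not\equiv0$. Thus $\eta$ can be recovered from $(F,U,\tau)$ at generic points. Note that $S(F,\tau)\not\equiv0$, and that a profile defines a profile at every nearby point.

\begin{lemma}\label{exist}
Let $f,v$ be germs at $(x_0,\tau_0)\in\R^2\times\R^2$. Suppose that $\nabla_hf$ and $\nabla_hv$ are everywhere linearly dependent and that $f(\cdot,\tau_0)$ is not constant. Then there are a germ $h$ and a profile $(F,U)$ with $f=F(h,\tau)$ and $v=U(h,\tau)$.
\end{lemma}

\begin{proof}
We may assume that the base point is the origin and that $f,v$ vanish there. For a germ $g$ write $\bar g(s,\tau)=g(s,0,\tau)$. After a rotation in $x_h$, $\bar f(s,0)$ vanishes to a finite order $n\ge1$.

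\emph{Step 1. One space variable.} Let $\mathcal R=\R\{s,\tau\}$. If $g\in\mathcal R$ and $g(s,0)$ has order $d\ge1$, let $\mathcal A_g$ be the ring of analytic functions of $(g,\tau)$. By the division theorem, $\mathcal R$ is a free $\mathcal A_g$-module with basis $1,s,\dots,s^{d-1}$. So $\mathcal R$ is integral over $\mathcal A_g$, and $[\Frac\mathcal R:\Frac\mathcal A_g]=d$.

Let $\mathcal L$ be the field generated by $\bar v$ over $\Frac\mathcal A_{\bar f}$. Let $q(X)$ be the minimal polynomial of $s$ over $\mathcal L$, and let $d=[\Frac\mathcal R:\mathcal L]$ be its degree. Denote by $W(X;y,\tau)$ the Weierstrass polynomial of $\bar f(X,\tau)-y$. Then $q$ divides $W(X;\bar f,\tau)$. Both are monic and $\mathcal R$ is integrally closed, so the factorization takes place in $\mathcal R[X]$.

Write $\bar f(s,0)=\pm\theta(s)^n$ with $\theta$ a local coordinate. At $\tau=0$ the roots of $W(X;\bar f,\tau)$ are
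$$X=\theta^{-1}\big(e^{2\pi ij/n}\theta(s)\big),\qquad j=1,\dots,n,$$
and each has order one in $s$. Therefore $\bar h:=q(0)\in\mathcal L\cap\mathcal R$ has order exactly $d$ at $\tau=0$.

The germ $\bar h$ satisfies a monic polynomial equation $p(\bar h;\bar f,\tau)=0$. Weierstrass division by $p$ shows that $\mathcal A_{\bar h}\subset\mathcal A_{\bar f}[\bar h]\subset\mathcal L$. Both $\Frac\mathcal A_{\bar h}$ and $\mathcal L$ have index $d$ in $\Frac\mathcal R$, so they coincide. Since $\bar f,\bar v\in\mathcal L$ are integral over $\mathcal A_{\bar h}$, they belong to it. Thus
$$\bar f=F(\bar h,\tau),\qquad\bar v=U(\bar h,\tau),\qquad S(\bar f,\tau)\bar h=P(\bar f,\bar v,\tau),$$
where the last identity, with $S\not\equiv0$, expresses that $\bar h\in\mathcal L$. Hence $(F,U)$ is a profile.

\emph{Step 2. Extension to two space variables.} Let $\mathcal J$ be the ring of germs $g$ for which $\nabla_hg$ and $\nabla_hf$ are everywhere linearly dependent. It contains $f,v,\tau$ and is closed under analytic composition. The map $g\mapsto\bar g$ is injective on $\mathcal J$. Indeed, near a point $(s,0,\tau)$ with $\partial_1f\ne0$, the germ $g$ is a function of $(f,\tau)$. If $\bar g=0$, then $g$ vanishes near that point, and hence identically.

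Put $h=P(f,v,\tau)/S(f,\tau)$. After clearing denominators, the equation $p(h;f,\tau)=0$ is an identity in $\mathcal J$ whose restriction holds, so it holds. Thus $h$ is integral over the ring of germs, and so is analytic. It lies in $\mathcal J$ and restricts to $\bar h$. By injectivity, $f=F(h,\tau)$ and $v=U(h,\tau)$.
\end{proof}

\begin{lemma}\label{uniq}
Let $(F,U)$ and $(\tilde F,\tilde U)$ be profiles at $(\eta_0,\tau_0)$ and $(\tilde\eta_0,\tau_0)$. Suppose that there are non-empty open sets $O_k$ shrinking to $(\eta_0,\tau_0)$, and analytic functions $\psi_k$ on $O_k$, such that
$$\sup_{O_k}|\psi_k-\tilde\eta_0|\to0,\qquad(F,U)=(\tilde F,\tilde U)(\psi_k,\tau)\ \text{ on }O_k .$$
Then there is a germ $\phi$ with $\phi(\eta_0,\tau_0)=\tilde\eta_0$, $\partial_\eta\phi\neq0$ and $(F,U)=(\tilde F,\tilde U)(\phi,\tau)$. Moreover $\phi=\psi_k$ on $O_k$ for large $k$.
\end{lemma}

\begin{proof}
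By continuity the two profiles take the same value at their base points. By \eqref{rat} for the second profile, $\psi_k$ agrees for large $k$ with the fixed quotient
$$\phi=\tilde P(F,U,\tau)/\tilde S(F,\tau).$$
Let $W(X;y,\tau)$ be the Weierstrass polynomial of $\tilde F(X,\tau)-y$. Then $W(\phi;F,\tau)=0$ on $O_k$. Clearing denominators and continuing analytically, we see that this holds near $(\eta_0,\tau_0)$. So $\phi$ is integral over the ring of germs, hence analytic, and $\phi(\eta_0,\tau_0)=\tilde\eta_0$. The identity $(F,U)=(\tilde F,\tilde U)(\phi,\tau)$ follows by analytic continuation from $O_k$.

At generic points $\partial_\eta F\ne0$, so $\psi_k$ is locally invertible in $\eta$ there. We may therefore exchange the two profiles. This gives an analytic inverse of $\phi$, and so $\partial_\eta\phi\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{unfold}]
For $\tau\in\Omega$, the analytic function $f(\cdot,\tau)$ is not constant on any open set. By Lemmas \ref{pot} and \ref{exist}, near every point of $\R^2\times\Omega$ we can write
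$$f=F(h,\tau),\qquad u_3=U(h,\tau)$$
with a profile $(F,U)$.

Consider two such representations at the same point, with functions $h$ and $\tilde h$. Arbitrarily close to it there are points where $\nabla_hf\ne0$, and near them $\tilde h$ is an analytic function of $(h,\tau)$. By Lemma \ref{uniq}, $\tilde h=\phi(h,\tau)$ with $\partial_\eta\phi\neq0$. So at each point the representations fall into two classes, according to the sign of $\partial_\eta\phi$. These classes form a double cover. It is trivial over the simply connected set $\R^2\times N$, and we select one sheet.

With this choice, the continuous field
$$|\partial_\eta F|(h,\tau)\,\nabla_hh$$
does not depend on the local representation. Locally it is the horizontal gradient of $\int^h|\partial_\eta F|\,d\eta$. Let $\lambda$ be its potential on each plane, normalized by $\lambda(0,\tau)=0$. Since $\nabla_hf=\partial_\eta F\,\nabla_hh$, we obtain (i). The last assertion of the lemma is clear from the construction.

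To prove (ii), fix $\tau_0\in N$. Identify two profiles over $\tau_0$ if they differ by a change of variable $\phi(\eta,\tau)$ with $\partial_\eta\phi>0$. Let $\mathcal X$ be the set of pairs consisting of such a class and a real number $l$. If the class is represented by $(F,U)$ at $(\eta_0,\tau_0)$, we take as basic neighborhoods of the pair the sets
$$\Big\{\Big(\text{class of }(F,U)\text{ at }(\eta,\tau_0),\ \ l+\int_{\eta_0}^\eta|\partial_\eta F(\cdot,\tau_0)|\Big):\ |\eta-\eta_0|<\epsilon\Big\}.$$
The integral is strictly increasing in $\eta$. So the projection $\mathcal X\to\R$ onto $l$ is a local homeomorphism.

By Lemma \ref{uniq}, two points of $\mathcal X$ whose neighborhoods always meet are equal. Thus $\mathcal X$ is Hausdorff. A local homeomorphism from a connected Hausdorff space to $\R$ is injective, because a maximal section over an interval has open and closed image.

Send each $x_h\in\R^2$ to the pair formed by the class of its profile and $\lambda(x_h,\tau_0)$. This map is continuous, so its image lies in one component of $\mathcal X$. Consequently, points of the plane with the same value of $\lambda$ have the same profile. In particular they have the same values of $f$ and $u_3$. This defines $\Phi_{\tau_0}$ and $\Upsilon_{\tau_0}$.

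Locally, these two functions are $F(\cdot,\tau_0)$ and $U(\cdot,\tau_0)$ reparametrized by $dl=|\partial_\eta F|\,d\eta$. So they are continuous, and $\Phi_{\tau_0}$ has slopes $\pm1$, with corners only at zeros of $\partial_\eta F$. Finally, cover $K\times\{\tau_0\}$ by finitely many local representations. In each of them, the preparation theorem bounds the number of zeros of $\partial_\eta F(\cdot,\tau)$ for $\tau$ near $\tau_0$. This completes the proof.
\end{proof}

\end{document}
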